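\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\xset}{\mathcal{X}}
\newcommand{\yset}{\mathcal{Y}}
\newcommand{\zset}{\mathcal{Z}}
\newcommand{\ball}{\mathcal{B}}
\newcommand{\sset}{\mathcal{S}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\Otil}{\widetilde{O}}
\newcommand{\gap}{\mathrm{Gap}}
\newcommand{\Play}{\mathtt{Play}}
\newcommand{\Estimate}{\mathtt{Estimate}}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{Variance Reduction for Bilinear Games in Every Geometry}
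\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $\widetilde{O}((m+n)/\epsilon^2)$ evaluations of $y^\top Ax$
suffice to solve $\min_{x\in\mathcal{X}}\max_{y\in\mathcal{Y}}y^\top Ax$ to
additive error $\epsilon$, for \emph{arbitrary} compact convex sets
$\mathcal{X}\subset\mathbb{R}^n$ and $\mathcal{Y}\subset\mathbb{R}^m$ on which
the payoff is bounded by $1$. At fixed accuracy this is the cost of
polylogarithmically many gradients, and it is optimal up to logarithmic
factors. Bounds of this form were known for particular domains, such as the
simplex. The same method lets two parties minimize a sum of Lipschitz convex
functions on the unit ball of any $d$-dimensional norm with
$\widetilde{O}(d/\epsilon^2)$ bits of communication. Our algorithm combines a
recursive form of follow-the-perturbed-leader with a reduced-variance estimator
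for sums of past gradients. Its analysis rests on a covering theorem for the
Bregman balls of Gaussian smoothing. Our bounds count queries and bits; we do
not bound the computation between queries.
\end{abstract}

\section{Introduction}

Bilinear games model linear programming, large-margin classification,
sequential games with hidden information, and games played on flows and
matchings. These problems share an objective and differ in their domains, and
their known complexity depends strongly on the domain. On the simplex and the
Euclidean ball, sampling gives algorithms that never see most of the payoff
matrix~\cite{GK95,CHW12}, and variance reduction combines sampling with a
$1/\eps$ rate~\cite{CJST19}. All of these methods need a distance generating
function whose range, the ``domain size'' $\Theta$, is logarithmic in the
dimension. Many domains have no such function; on the cube $[-1,1]^n$ the range
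is $\Omega(n)$. Carmon, Jin, Sidford and Tian~\cite{CJST19} point out this
difficulty, and the ways around it have been specific to the domain at
hand~\cite{Sherman17}.

We ask whether the domain matters at all for the amount of information needed
to solve the game. Consider
\begin{equation}\label{eq:game}
\min_{x\in\xset}\max_{y\in\yset}\,y^\top Ax,
\qquad\text{where } |y^\top Ax|\le1\text{ for all }x\in\xset,\ y\in\yset.
\end{equation}
The sets $\xset\subset\R^n$ and $\yset\subset\R^m$ are known, nonempty, compact
and convex, and otherwise arbitrary. The matrix $A$ is unknown. A \emph{payoff
query} names a pair $(x,y)\in\xset\times\yset$ and receives the number
$y^\top Ax$. The goal is a pair with
\[
\gap(x,y):=\max_{y'\in\yset}(y')^\top Ax-\min_{x'\in\xset}y^\top Ax'\le\eps .
\]
Learning $A$ takes $mn$ such queries, and computing one gradient takes $m+n$.
Our main result (Theorem~\ref{thm:game}) is that
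\begin{equation}\label{eq:main}
\Otil\big((m+n)/\eps^2\big)
\end{equation}
queries suffice for every $\xset$ and $\yset$, where $\Otil$ hides fixed powers
of $\log(mn/\eps)$.

\subsection{Our approach}

Each player runs a no-regret method based on the smoothed support function
$\Phi(\theta)=\E\max_{x\in\xset}\inner{\theta+\gamma}{x}$, where $\gamma$ is
Gaussian. A classical theorem of convex geometry chooses the covariance of
$\gamma$ so that the domain size is $\Theta=O(n\log n)$. We accept this large
value, run $\Theta/\eps^2$ rounds, and make the average round cost only
polylogarithmically many queries.

To do so we measure \emph{sums} of gradients. By bilinearity, a linear
measurement of a sum of $\tau$ gradients costs no more than a measurement of
one gradient. We arrange the rounds in a binary tree and spend $\Otil(\tau)$
measurements on a block of $\tau$ rounds. Our first contribution is a recursive
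method whose only requirement is that the error $e$ in each block sum has a
small Bregman divergence $D_\theta(\pm e)$. In dual terms, $e$ must be small on
a ball $\zset_\theta(\mu)$ of possible movements of the player, whose radius
$\mu$ is proportional to $\tau$. The requirement is uniform over this ball, so
it allows the opponent to react to our estimation errors.

Our second contribution shows that $\Otil(\tau)$ measurements can meet this
requirement. The ball $\zset_\theta(\mu)$ may have Gaussian width about
$\sqrt{\mu n}$, which is too large. We prove that for every convex body,
\begin{equation}\label{eq:intro-structure}
\zset_\theta(\mu)\ \subseteq\ \sset+\delta\cdot\mathrm{conv}(\xset\cup-\xset)
\qquad\text{for a finite set $\sset$ of width }\Otil(\mu/\delta).
\end{equation}
Bounded gradients barely see the second summand. To estimate a gradient on
$\sset$ we use variance reduction. Half of the measurements produce a reference
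vector, and the other half give an unbiased estimate of the difference from it.
With $r$ measurements this lowers the factor multiplying the width from
$r^{-1/2}$ to $r^{-1}$, which is what makes the total cost linear in $n$.

\subsection{Method complexity compared with prior art}

\paragraph{Comparison with gradient methods.}
Mirror-prox~\cite{Nemirovski04} computes $O(L\Theta/\eps)$ gradients when the
gradient mapping is $L$-Lipschitz. In the norms induced by $\xset$ and $\yset$
we have $L\le1$, but $\Theta$ can be of the order of the dimension. The
resulting bound is then no better than learning $A$. For simplex--simplex and
ball--simplex games, $\Otil(\eps^{-2/3})$ gradients suffice~\cite{KOS26}; see
\cite{KS25,WF26} for lower bounds. On those two domains this is better
than~\eqref{eq:main}. For general sets we know of no published bound below $mn$
queries.

\paragraph{Comparison with sublinear methods.}
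The bound~\eqref{eq:main} has the same form as those of Grigoriadis and
Khachiyan~\cite{GK95} for two simplices and of Clarkson, Hazan and
Woodruff~\cite{CHW12} for a ball and a simplex. Their queries are single
entries of $A$. Ours evaluate the payoff at arbitrary points of the domain, a
notion that does not depend on a choice of coordinates.

\paragraph{What we do not prove.}
The methods above also have running time guarantees, as do those
of~\cite{CJST19,CJJS24}. Ours has none, because it constructs the set $\sset$
in~\eqref{eq:intro-structure}, which can be exponentially large. In particular
we do not improve the running time of~\cite{CJST19}. The dependence on the
dimension in~\eqref{eq:main} is optimal up to logarithms
(Proposition~\ref{prop:lower}). We do not know whether $\eps^{-2}$ can be
replaced by $\eps^{-1}$.

\subsection{Additional contributions}

Our main technical statement concerns online linear optimization
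(Theorem~\ref{thm:regret}). On every convex body in $\R^n$ it gives regret
$O(\sqrt{nT\log n})$ from polylogarithmically many linear measurements of past
rewards per round, on average. Up to the logarithm, this is the worst-case
regret with full information.

The measurement directions are public Gaussian vectors, so the method is also a
gradient compression scheme. It lets $k$ machines solve any Lipschitz convex or
convex-concave problem in any $d$-dimensional norm with $\Otil(kd/\eps^2)$ bits
(Theorem~\ref{thm:comm}). For general domains, the cutting-plane approach of
Tsitsiklis and Luo~\cite{TL87} uses $\Otil(d^2)$ bits for two machines. Bounds
linear in $d$ follow from quantized mirror descent for $\ell_p$
norms~\cite{MT20}.

\subsection{Related work}

Follow-the-perturbed-leader is analyzed in~\cite{KV05}, and its description
through a smoothed potential is due to~\cite{ALST14}. Summing over a binary
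tree is standard in differential privacy~\cite{DNPR10}, and sketches of
accumulated gradients appear in distributed learning~\cite{IRUBSA19}. Our use
of a different regularization level at each time scale is related to the prox
multi-point method of~\cite{KOS26}. Queries of the form $y^\top Ax$ are studied
in~\cite{RWZ20}.

Our estimator follows the pattern of~\cite{CJST19}, a reference point plus an
unbiased correction. The reference point comes from the low $M^*$
estimate~\cite{PT86}, and the last step resembles the Dantzig
selector~\cite{CT07}. The proof of~\eqref{eq:intro-structure} uses two
classical arguments: the one behind Pisier's $K$-convexity
bound~\cite{Pisier89}, and the Gaussian shift proof of the dual Sudakov
inequality~\cite{LT91}. The statement is close in spirit to the generalized
dual Sudakov problem for log-concave measures~\cite{MMP19}, on which we do not
rely.

\subsection{Paper outline}

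Section~\ref{sec:notation} fixes notation. Section~\ref{sec:framework} develops
the online method, the covering theorem and the estimator.
Section~\ref{sec:games} applies them to bilinear games, and
Section~\ref{sec:ext} treats distributed problems, composite problems and
inexact answers. The appendix states the standard facts we use and proves one
lemma.

\section{Notation}\label{sec:notation}

\paragraph{General conventions.}
The letter $C$ denotes an absolute constant whose value may change between
occurrences. We write $\gamma,\gamma'$ for independent standard Gaussian
vectors. The \emph{width} of a bounded set $\sset\subset\R^n$ is
$W(\sset):=\E\sup_{x\in\sset}|\inner{\gamma}{x}|$. Since
$\E|\inner{\gamma}{x}|=\sqrt{2/\pi}\,\norm{x}_2$, every $x\in\sset$ has
$\norm{x}_2\le2W(\sset)$. We set $L:=\lceil\log_2(2n)\rceil$ from now on.

\paragraph{Norms and coordinates.}
Fix a compact convex set $\xset$. Passing to its span, assume that it spans
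$\R^n$. Let $\norm{\cdot}$ be the norm with unit ball
$\ball=\mathrm{conv}(\xset\cup-\xset)$. The dual norm is
$\norm{g}_*=\max_{x\in\xset}|\inner{g}{x}|$, with unit ball $\ball_*$. By
Fact~\ref{fact:position} in Appendix~\ref{app:standard}, we can change
coordinates, keeping the pairing $\inner{g}{x}$ unchanged, so that
\begin{equation}\label{eq:position}
\E\norm{\gamma}=1\quad\text{and}\quad\E\norm{\gamma}_*\le\Theta,
\qquad\text{where }2\le\Theta=O(n\log(2n)).
\end{equation}
Thus $W(\ball_*)=1$. This gives the first inequality below, and the second
follows by duality:
\begin{equation}\label{eq:norms}
\norm{g}_2\le2\norm{g}_*,\qquad\norm{x}\le2\norm{x}_2 .
\end{equation}

\paragraph{The potential.}
Let $h(\theta)=\max_{x\in\xset}\inner{\theta}{x}$ and
$\Phi(\theta)=\E h(\theta+\gamma)$. The function $\Phi$ is smooth and convex,
$\Phi\ge h$ by Jensen's inequality, and $\Phi(0)\le\Theta$. The gradient of $h$
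exists almost everywhere and lies in $\xset$, so
$\nabla\Phi(\theta)=\E\nabla h(\theta+\gamma)\in\xset$. By Pinsker's
inequality, the total variation distance between $\gamma$ and $\gamma+w$ is at
most $\norm{w}_2/2$. Hence
\begin{equation}\label{eq:lip}
\norm{\nabla\Phi(\theta+w)-\nabla\Phi(\theta)}\le\min\{\norm{w}_2,\,2\}.
\end{equation}

\paragraph{Bregman balls.}
Write
$D_\theta(w):=\Phi(\theta+w)-\Phi(\theta)-\inner{\nabla\Phi(\theta)}{w}$.
Integrating~\eqref{eq:lip} along a segment and using~\eqref{eq:norms} gives
\begin{equation}\label{eq:D}
0\le D_\theta(w)\le\min\{\norm{w}_*^2,\ 2\norm{w}_*\}.
\end{equation}
For $\mu>0$, the \emph{Bregman ball} is the sublevel set of the conjugate of
$D_\theta$,
\[
\zset_\theta(\mu):=\{z\in\R^n\mid\inner{w}{z}-D_\theta(w)\le\mu
\text{ for all }w\in\R^n\}.
\]
Testing against vectors with $\norm{w}_*=\sqrt\mu$ and using~\eqref{eq:D} shows
that $\zset_\theta(\mu)\subseteq2\sqrt\mu\,\ball$.

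\section{Regret minimization from few measurements}\label{sec:framework}

We study the following online problem. In round $t=1,\dots,T$ the learner plays
$x_t\in\xset$, and an adversary picks a reward vector $g_t\in\ball_*$. The
adversary may use everything that has happened so far. The regret is
\[
\mathrm{Reg}:=\max_{x\in\xset}\sum_{t=1}^T\inner{g_t}{x-x_t}.
\]
The learner never sees $g_t$. Instead it can take \emph{measurements}: it names
a vector $u$ and an interval of past rounds, and receives $\inner{u}{g}$, where
$g$ is the average reward vector over that interval. Throughout, $T=2^H$ for an
integer $H\ge1$.

Section~\ref{ssec:outer} reduces this problem to an estimation oracle.
Section~\ref{ssec:cover} proves~\eqref{eq:intro-structure}, and
Section~\ref{ssec:oracle} uses it to implement the oracle.

\subsection{A recursive method with an estimation oracle}\label{ssec:outer}

\begin{definition}\label{def:oracle}
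A \emph{$(\mu,\delta)$-estimation oracle} receives $\theta\in\R^n$ and access
to a vector $g\in\ball_*$. It returns $\hat g\in\ball_*$ such that, with
probability at least $1-\delta/4$,
\[
|\inner{\hat g-g}{z}|\le\delta\quad\text{for all }z\in\zset_\theta(\mu).
\]
\end{definition}

We use this guarantee through the following lemma.

\begin{lemma}\label{lem:dual}
If $\inner{w}{z}\le\mu$ for all $z\in\zset_\theta(\mu)$, then
$D_\theta(w)\le\mu$.
\end{lemma}

\begin{proof}
Let $z=\nabla D_\theta(w)$ and $M=\inner{w}{z}-D_\theta(w)$. By convexity,
$\inner{w'}{z}-D_\theta(w')\le M$ for all $w'$. If $M\le\mu$, then
$z\in\zset_\theta(\mu)$, and $M\ge0$ gives $D_\theta(w)\le\inner{w}{z}\le\mu$.
If $M>\mu$, then $(\mu/M)z\in\zset_\theta(\mu)$ because $D_\theta\ge0$. In that
case $\inner{w}{z}\le M$, so $D_\theta(w)\le0$.
\end{proof}

Algorithm~\ref{alg:play} plays the first half of a block of rounds, estimates
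the sum of its rewards, and plays the second half from a shifted center. The
regularization level $\alpha_\ell$ grows slightly with the height $\ell$ of the
block. This growth absorbs the estimation errors.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{$\Play(\ell,\theta)$, which plays the next $2^\ell$ rounds}
\label{alg:play}
\KwIn{Height $\ell\le H$ and center $\theta\in\R^n$}
\KwData{$\alpha>0$, \ $\beta=\frac{\alpha}{2H}$, \
$\alpha_\ell=\alpha+2\beta\ell$, \ $\delta=\frac1{\alpha H}$}
\lIf{$\ell=0$}{play $\nabla\Phi(\theta)$ and return}
$\Play(\ell-1,\theta)$\;
Let $g$ be the average reward vector of the $\tau=2^{\ell-1}$ rounds just
played\;
$\hat g\gets$ output of a $(2\tau/\alpha^2,\delta)$-estimation oracle on
$\theta$ and $g$\;
$\Play\big(\ell-1,\ \theta+\tau\hat g/(\alpha_{\ell-1}+\beta)\big)$\;
\end{algorithm}

\begin{proposition}\label{prop:outer}
The call $\Play(H,0)$ satisfies $\E\,\mathrm{Reg}\le2\alpha\Theta+3T/\alpha$.
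\end{proposition}

\begin{proof}
For $a>0$ define
$\Psi^\theta_a(v)=a\,[\Phi(\theta+v/a)-\Phi(\theta)]$. Convexity of $\Phi$
gives
\begin{equation}\label{eq:subadd}
\Psi^\theta_{a+b}(v+v')\le\Psi^\theta_a(v)+\Psi^\theta_b(v').
\end{equation}
Taking $v'=0$ shows that $\Psi^\theta_a(v)$ is nonincreasing in $a$.

We assign a \emph{charge} to every call. A call of height $0$ has charge
$1/\alpha$. A call of positive height, with $e=\tau(\hat g-g)$, has charge
\[
\Psi^\theta_\beta(e)+\Psi^\theta_\beta(-e)
=\beta D_\theta(e/\beta)+\beta D_\theta(-e/\beta).
\]
Consider a call $\Play(\ell,\theta)$, and let $G$ be the sum of the reward
vectors in its rounds. We claim that, for every outcome of the randomness, its
reward $\sum_t\inner{g_t}{x_t}$ is at least $\Psi^\theta_{\alpha_\ell}(G)$
minus the total charge of the call and its descendants.

For $\ell=0$, the bound~\eqref{eq:D} gives
$\inner{G}{\nabla\Phi(\theta)}=\Psi^\theta_\alpha(G)-\alpha D_\theta(G/\alpha)
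\ge\Psi^\theta_\alpha(G)-1/\alpha$. For $\ell\ge1$, let $a=\alpha_{\ell-1}$,
let $G_1=\tau g$ and $G_2$ be the sums over the two halves, and let
$\theta'=\theta+(G_1+e)/(a+\beta)$ be the second center. By induction, the
reward plus the charges of the descendants is at least
\begin{align*}
\Psi^\theta_a(G_1)+\Psi^{\theta'}_a(G_2)
&\ge\Psi^\theta_a(G_1)+\Psi^{\theta'}_{a+\beta}(G_2)\\
&=\big[\Psi^\theta_a(G_1)-\Psi^\theta_{a+\beta}(G_1+e)\big]
+\Psi^\theta_{a+\beta}(G_1+e+G_2)\\
&\ge-\Psi^\theta_\beta(e)
+\big[\Psi^\theta_{a+2\beta}(G_1+G_2)-\Psi^\theta_\beta(-e)\big],
\end{align*}
where the last step applies~\eqref{eq:subadd} twice. Since
$a+2\beta=\alpha_\ell$, the claim follows.

At the root, $\alpha_H=2\alpha$ and
$\Psi^0_{2\alpha}(G)\ge h(G)-2\alpha\Theta$. The regret is therefore at most
$2\alpha\Theta$ plus the sum of all charges. Calls of height $0$ contribute
$T/\alpha$.

Now fix a call of positive height and let $\mu=2\tau/\alpha^2=\tau\delta/\beta$.
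If the oracle succeeds, then $|\inner{e/\beta}{z}|\le\mu$ on
$\zset_\theta(\mu)$. By Lemma~\ref{lem:dual} the charge is then at most
$2\beta\mu=2\tau\delta$. If the oracle fails, \eqref{eq:D} bounds the charge by
$4\norm{e}_*\le8\tau$. The expected charge is thus at most $4\tau\delta$. There
are $T/(2\tau)$ calls at each of the $H$ positive heights, and together they
contribute at most $2TH\delta=2T/\alpha$.
\end{proof}

\subsection{Covering the Bregman ball}\label{ssec:cover}

We begin with a consequence of Pisier's argument, proved in
Appendix~\ref{app:noise}. It says that knowing a small part of a Gaussian input
reveals little about a bounded output, in every norm.

\begin{lemma}\label{lem:noise}
Let $f:\R^n\to\ball$ be measurable and let $s\in(0,1)$. Then
\[
\E_\gamma\Big\|\E_{\gamma'}f\big(s\gamma+\sqrt{1-s^2}\,\gamma'\big)
-\E f(\gamma')\Big\|\le8Ls .
\]
\end{lemma}

Consequently a noisy copy of $w$ determines $\nabla\Phi(\theta+w)$
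approximately. A noisy copy of a short vector carries little information, so
these gradients take few essentially different values.

\begin{lemma}\label{lem:cover}
Let $\theta\in\R^n$, $t>0$ and $\sigma\in(0,1]$. The set
$\mathcal{R}_t=\{\nabla D_\theta(w)\mid\norm{w}_2\le t\}$ can be partitioned
into at most $4\exp\big((64Lt/\sigma)^2\big)$ cells, each of diameter at most
$\sigma$ in $\norm{\cdot}$.
\end{lemma}

\begin{proof}
Let $s=\sigma/(64L)$, let $P_w$ be the law of $w+s\gamma$, and define
\[
F(v)=\E\nabla h\big(\theta+v+\sqrt{1-s^2}\,\gamma'\big)-\nabla\Phi(\theta).
\]
Lemma~\ref{lem:noise}, applied to $f=\nabla h(\theta+w+\cdot)$, gives
$\E\norm{F(w+s\gamma)-\nabla D_\theta(w)}\le\sigma/8$. By Markov's inequality,
the set $E_w=\{v\mid\norm{F(v)-\nabla D_\theta(w)}\le\sigma/4\}$ has
$P_w(E_w)\ge1/2$. The density $dP_w/dP_0$ has second moment
$\exp(\norm{w}_2^2/s^2)$ under $P_0$. For $\norm{w}_2\le t$, the
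Cauchy--Schwarz inequality therefore gives
\[
\tfrac14\le P_w(E_w)^2\le P_0(E_w)\,\exp(t^2/s^2).
\]
Points of $\mathcal{R}_t$ at distance more than $\sigma/2$ have disjoint sets
$E_w$. Hence a family of points with all pairwise distances above $\sigma/2$
has at most $4\exp(t^2/s^2)$ members. Take a maximal such family and assign
each point of $\mathcal{R}_t$ to a nearest member.
\end{proof}

Next we approximate each point of the Bregman ball by a chain of such
gradients. Along the chain, the Euclidean length of the links shrinks at the
same rate as the square root of their entropy grows.

\begin{proposition}\label{prop:cover}
Let $\theta\in\R^n$, $\mu>0$ and $\sigma\in(0,1]$, and let $J\ge1$ be an
integer with $2^J\ge\mu/\sigma^2$. There is a finite set $\sset\subset\R^n$
such that
\[
\zset_\theta(\mu)\subseteq\sset+5J\sigma\,\ball,\qquad
W(\sset)\le\frac{500LJ\mu}{\sigma},\qquad
\max_{x\in\sset}\norm{x}\le2\sqrt\mu+5J\sigma .
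\]
\end{proposition}

\begin{proof}
Fix $z\in\zset_\theta(\mu)$ and $t>0$. Let $w$ maximize the concave function
$\inner{w}{z}-D_\theta(w)$ subject to $\norm{w}_2\le t$. The optimality
condition reads $z-\nabla D_\theta(w)=\lambda w$, where $\lambda\ge0$, and
$\lambda=0$ unless $\norm{w}_2=t$. Convexity and $D_\theta(0)=0$ give
$\inner{w}{\nabla D_\theta(w)}\ge D_\theta(w)$, so
\[
\mu\ge\inner{w}{z}-D_\theta(w)\ge\lambda\norm{w}_2^2=\lambda t^2 .
\]
Therefore $\norm{z-\nabla D_\theta(w)}_2=\lambda t\le\mu/t$.

Apply this with $t_j=2^j\sigma$ for $j=0,\dots,J$. We obtain points
$z_j\in\mathcal{R}_{t_j}$ with $\norm{z-z_j}_2\le\mu/t_j$, and we write
\begin{equation}\label{eq:chain}
z=z_0+\sum_{j=1}^J(z_j-z_{j-1})+(z-z_J).
\end{equation}
By~\eqref{eq:lip}, $\norm{z_0}\le\sigma$. By~\eqref{eq:norms} and the choice of
$J$, $\norm{z-z_J}\le2\mu/t_J\le2\sigma$. For $j\ge1$, both $z_j$ and $z_{j-1}$
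lie in $\mathcal{R}_{t_j}$, and $\norm{z_j-z_{j-1}}_2\le3\mu/t_j$.

Partition $\mathcal{R}_{t_j}$ as in Lemma~\ref{lem:cover}. Consider each
ordered pair of cells, possibly equal. If there are points $p$ in the first
cell and $p'$ in the second with $\norm{p-p'}_2\le3\mu/t_j$, place one such
difference $p-p'$ in a set $\sset_j$. This set does not depend on $z$, and
$z_j-z_{j-1}$ is within $2\sigma$ of one of its members in $\norm{\cdot}$.
By~\eqref{eq:chain}, $z$ is within $(2J+3)\sigma\le5J\sigma$ of the Minkowski
sum $\sset=\sset_1+\dots+\sset_J$.

With $M_j=64L\,2^j$ we have $|\sset_j|\le16\exp(2M_j^2)$, and so
$2\log(2|\sset_j|)\le5M_j^2$. Fact~\ref{fact:conc} gives
\[
W(\sset_j)\le\frac{3\mu}{2^j\sigma}\cdot\sqrt5\,M_j\le\frac{500L\mu}{\sigma}.
\]
Summing over $j$ bounds $W(\sset)$. Finally, delete the points of $\sset$ that
are farther than $5J\sigma$ from $\zset_\theta(\mu)$. Since
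$\zset_\theta(\mu)\subseteq2\sqrt\mu\,\ball$, this gives the last claim.
\end{proof}

\subsection{Implementation of the estimation oracle}\label{ssec:oracle}

Algorithm~\ref{alg:est} estimates a vector $g\in\ball_*$ on a given finite set
$\sset$. It tolerates an error of $1/r$ in each measurement, which we will need
in Section~\ref{sec:ext}. Ties are broken by a fixed rule.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{$\Estimate(\sset,r)$}\label{alg:est}
\KwIn{Finite set $\sset\subset\R^n$, integer $r$, measurements of
$g\in\ball_*$}
Draw a standard Gaussian $U_1\in\R^{r\times n}$ and measure $b_1$ with
$\norm{b_1-U_1g}_\infty\le1/r$\;
$\bar g\gets\argmin_{g'\in\ball_*}\norm{b_1-U_1g'}_\infty$
\tcp*{reference point}
Draw a fresh standard Gaussian $U_2\in\R^{r\times n}$ and measure $b_2$ with
$\norm{b_2-U_2g}_\infty\le1/r$\;
$\tilde g\gets\bar g+\frac1rU_2^\top(b_2-U_2\bar g)$
\tcp*{reduced-variance estimate}
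\Return $\hat g\in\argmin_{g'\in\ball_*}\max_{x\in\sset}
|\inner{\tilde g-g'}{x}|$\;
\end{algorithm}

\begin{lemma}\label{lem:est}
Let $q\ge1$, $r\ge q^2$ and $R=\max_{x\in\sset}\norm{x}$. With probability at
least $1-7e^{-q^2/2}$, the output of Algorithm~\ref{alg:est} satisfies
\[
\max_{x\in\sset}|\inner{\hat g-g}{x}|
\le C\Big(\frac{qR}{\sqrt r}+\frac{q^2\,W(\sset)}{r}\Big).
\]
\end{lemma}

\begin{proof}
Let $v=g-\bar g\in2\ball_*$. Since $g$ is feasible in the definition of
$\bar g$, we have $\norm{U_1v}_\infty\le2/r$ and hence
$\norm{U_1v}_2\le2/\sqrt r$. Fact~\ref{fact:dev}, applied to the set $2\ball_*$
of width $2$, gives
\begin{equation}\label{eq:ref}
\norm{v}_2\le Cq/\sqrt r
\end{equation}
except with probability $2e^{-q^2}$.

Condition on everything before $U_2$ is drawn, and write $\nu=b_2-U_2g$.
Suppose that $v\neq0$; otherwise the first two terms in~\eqref{eq:three} below
are absent. Let $\chi=\norm{U_2v}_2/\norm{v}_2$. The restriction of $U_2$ to
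$v^\perp$ is independent of $U_2v$. Hence
$U_2^\top U_2v=\chi^2v+\chi\norm{v}_2\gamma_\perp$, where $\gamma_\perp$ is a
standard Gaussian vector in $v^\perp$. This gives
\begin{equation}\label{eq:three}
\tilde g-g=\Big(\frac{\chi^2}{r}-1\Big)v
+\frac{\chi\norm{v}_2}{r}\,\gamma_\perp+\frac1rU_2^\top\nu .
\end{equation}
We bound the inner product of each term with all $x\in\sset$ at once.

\emph{First term.} Fact~\ref{fact:dev}, applied to a single unit vector, gives
$|\chi-\sqrt r|\le Cq$ except with probability $2e^{-q^2}$. As $r\ge q^2$, we
get $\chi\le C\sqrt r$ and $|\chi^2/r-1|\le Cq/\sqrt r$. Since
$|\inner{v}{x}|\le2R$, this term contributes at most $CqR/\sqrt r$.

\emph{Second term.} By Jensen's inequality, projecting $\sset$ onto $v^\perp$
does not increase its width. Fact~\ref{fact:conc} then gives
$\max_{x\in\sset}|\inner{\gamma_\perp}{x}|\le3qW(\sset)$ except with
probability $e^{-q^2/2}$. With~\eqref{eq:ref}, this term contributes at most
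$Cq^2W(\sset)/r$.

\emph{Third term.} Fact~\ref{fact:dev}, applied to $\sset$, gives
$\norm{U_2x}_2\le\sqrt r\norm{x}_2+CqW(\sset)\le C\sqrt r\,W(\sset)$ for all
$x\in\sset$, except with probability $2e^{-q^2}$. Since
$\norm{\nu}_2\le1/\sqrt r$, this term contributes at most $CW(\sset)/r$.

This proves the claimed bound for $\tilde g$ in place of $\hat g$. The vector
$g$ is feasible in the definition of $\hat g$, so the error of $\hat g$ on
$\sset$ is at most twice that of $\tilde g$.
\end{proof}

We can now assemble the online method.

\begin{theorem}\label{thm:regret}
Let $\xset\subset\R^n$ be any compact convex set, let $\Theta=O(n\log(2n))$ be
as in~\eqref{eq:position}, and let $T=2^H\ge\Theta$. There is a learner that
takes $O(T\log(2n)\log^6T)$ measurements and satisfies, against every adaptive
adversary,
\[
\E\,\mathrm{Reg}\le5\sqrt{\Theta T}.
\]
All measurement directions are independent standard Gaussian vectors in the
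coordinates of~\eqref{eq:position}.
\end{theorem}

\begin{proof}
We run $\Play(H,0)$ with $\alpha=\sqrt{T/\Theta}\in[1,\sqrt T]$. The regret
bound then follows from Proposition~\ref{prop:outer}, once we implement a
$(\mu,\delta)$-estimation oracle for $\mu=2\tau/\alpha^2$,
$\delta=1/(\alpha H)$ and $1\le\tau\le T/2$.

Given $\theta$, let $\sset$ be the set from Proposition~\ref{prop:cover} with
$J=20H$ and $\sigma=1/(400\alpha H^2)$. These parameters are admissible because
$\mu/\sigma^2=320000\,\tau H^4\le160000\cdot2^HH^4\le2^{20H}$. They give
\[
5J\sigma=\frac\delta4,\qquad
W(\sset)\le\frac{CLH^3\tau}{\alpha},\qquad
R\le\frac{4\sqrt\tau}{\alpha}.
\]
The oracle calls $\Estimate(\sset,r)$ with $r=C_1LH^5\tau$, for a large
absolute integer $C_1$. Its Gaussian matrices are drawn after $\theta$ and $g$
are determined, so Lemma~\ref{lem:est} applies conditionally on the past. Take
$q^2=10H$, so that $7e^{-q^2/2}\le\delta/4$. With probability at least
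$1-\delta/4$,
\[
\max_{x\in\sset}|\inner{\hat g-g}{x}|
\le\frac{C}{\sqrt{C_1}\,\alpha H^2}+\frac{C}{C_1\alpha H}\le\frac\delta2 .
\]
Every $z\in\zset_\theta(\mu)$ is within $\delta/4$ of $\sset$, and
$\norm{\hat g-g}_*\le2$. Hence $|\inner{\hat g-g}{z}|\le\delta$, as
Definition~\ref{def:oracle} requires.

At each of the $H$ positive heights there are $T/(2\tau)$ calls, and each takes
$2r$ measurements. The total is $C_1LH^6T$.
\end{proof}

\section{Application to bilinear games}\label{sec:games}

\subsection{The query bound}

\begin{theorem}\label{thm:game}
Let $\xset\subset\R^n$ and $\yset\subset\R^m$ be any nonempty compact convex
sets, let $d=m+n$, and let $\eps\in(0,1)$. There is a randomized algorithm
that, for every $A$ satisfying the bound in~\eqref{eq:game}, makes
\[
O\Big(\frac{d}{\eps^2}\,\log^2d\,\log^6\frac d\eps\Big)
\]
payoff queries and outputs $(\bar x,\bar y)\in\xset\times\yset$ with
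$\E\,\gap(\bar x,\bar y)\le\eps$.
\end{theorem}

\begin{proof}
Choose $\Theta=O(d\log d)$ so that~\eqref{eq:position} holds for both sets, and
let $T$ be the least power of two with $T\ge100\Theta/\eps^2$. Run one copy of
the learner of Theorem~\ref{thm:regret} on $\xset$ and another on $\yset$. In
round $t$ they play $x_t$ and $y_t$. Their rewards are the linear functions
$x\mapsto-y_t^\top Ax$ and $y\mapsto y^\top Ax_t$. By~\eqref{eq:game}, each has
dual norm at most $1$ for the learner that receives it.

A measurement by the first learner asks for $-y^\top Au$, where $u$ lies in the
span of $\xset$ and $y$ is an average of some of the points $y_t$. By convexity
$y\in\yset$. Since $u\in\norm{u}\cdot\mathrm{conv}(\xset\cup-\xset)$, we can
write $u=ax-a'x'$ with $x,x'\in\xset$, $a,a'\ge0$ and $a+a'=\norm{u}$. The
payoff queries $(x,y)$ and $(x',y)$ therefore answer the measurement. The
second learner is served in the same way, and the query count follows from
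Theorem~\ref{thm:regret}.

Let $\bar x$ and $\bar y$ be the averages over all $T$ rounds. In the sum of
the two regrets the terms $y_t^\top Ax_t$ cancel, leaving
$T\cdot\gap(\bar x,\bar y)$. Hence
$\E\,\gap(\bar x,\bar y)\le10\sqrt{\Theta/T}\le\eps$.
\end{proof}

For example, consider a finite zero-sum game with payoffs in $[-1,1]$, in which
actions have known feature vectors in $\R^d$ and the payoff is an unknown
bilinear function of the features. Take $\xset$ and $\yset$ to be the convex
hulls of the features. Theorem~\ref{thm:game} finds an approximate equilibrium
from $\Otil(d/\eps^2)$ expected payoffs of mixed strategies, however many
actions there are. The actions may be paths, matchings, spanning trees or
policies in a game tree.

\subsection{Optimality in the dimension}

The following standard argument shows that the linear dependence on $m+n$ is
necessary. It applies with the roles of the players exchanged as well.

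\begin{proposition}\label{prop:lower}
Let $\xset$ be the Euclidean unit ball of $\R^n$ and let $\yset=\{1\}$. An
algorithm that makes at most $k$ payoff queries and guarantees
$\E\,\gap\le1/2$ has $k\ge n/4$.
\end{proposition}

\begin{proof}
Let $A=a^\top$ for a uniformly random unit vector $a$, and fix the coins of the
algorithm. We may assume that $k\le n$ and that the queries are orthonormal.
Let $P$ be the projection onto their span. By rotation invariance, the answers
are distributed as the first $k$ coordinates of $a$, and the conditional mean
of $a$ given the answers is $Pa$. The gap of the output $\bar x$ is
$1+\inner{a}{\bar x}$. Its expectation is at least
$1-\E\norm{Pa}_2\ge1-\sqrt{k/n}$.
\end{proof}

\section{Extensions}\label{sec:ext}

\subsection{Distributed finite-sum problems}

Suppose that machine $i\in\{1,\dots,k\}$ holds a function $f_i(x,y)$ that is
convex in $x$ and concave in $y$. The domain $\xset\times\yset\subset\R^d$ is
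compact, convex and known to all. Let
$g_i(x,y)\in\partial_xf_i(x,y)\times\partial_y(-f_i)(x,y)$ be a subgradient
mapping. The machines share random coins and broadcast their messages. They
want a point with small duality gap for $f=\frac1k\sum_if_i$.

\begin{theorem}\label{thm:comm}
Assume that $|\inner{g_i(z)}{z'-z''}|\le1$ for all $i$ and all
$z,z',z''\in\xset\times\yset$. Then the machines can agree on a point with
expected duality gap at most $\eps$, using $\Otil(kd/\eps^2)$ bits of
communication in expectation.
\end{theorem}

When $\yset$ is a single point, this covers the minimization of an average of
$1$-Lipschitz convex functions over the unit ball of any norm, after dividing
the functions by $2$.

\begin{proof}
Translate the domain so that it contains the origin. Every machine simulates
the same run of the learner of Theorem~\ref{thm:regret} on $\xset\times\yset$,
with $T$ the least power of two that is at least $25\Theta/\eps^2$. When the
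learner plays $z_t$, its reward vector is $-\frac1k\sum_ig_i(z_t)$. Each
$g_i(z_t)$ lies in $\ball_*$ by assumption.

The measurement directions come from the shared coins. To answer a measurement
$u$, machine $i$ averages its own vectors $-g_i(z_t)$ over the requested
interval, takes the inner product with $u$, and broadcasts the result rounded
to a multiple of $1/r$. The mean of these $k$ numbers has error at most $1/r$,
which Algorithm~\ref{alg:est} allows. Each inner product has expected absolute
value at most $\E\norm{u}=1$. By Jensen's inequality, a prefix code for the
integers therefore uses $O(\log r)$ bits per message in expectation.

All machines see the same measurements, so they compute the same points $z_t$
without further communication. For a convex-concave function, the duality gap
of $\frac1T\sum_tz_t$ is at most $\mathrm{Reg}/T$; see
\cite[Appendix~A.1]{CJST19}. Its expectation is at most
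$5\sqrt{\Theta/T}\le\eps$.
\end{proof}

\subsection{Composite problems}

Theorem~\ref{thm:game} extends to objectives $y^\top Ax+\phi(x)-\psi(y)$, where
$\phi$ and $\psi$ are known continuous convex functions with values in $[0,1]$.
Replace the two sets by
\[
\xset'=\{(x,s,1)\mid x\in\xset,\ \phi(x)\le s\le1\},\qquad
\yset'=\{(y,1,t)\mid y\in\yset,\ \psi(y)\le t\le1\}.
\]
On these sets the payoff $y^\top Ax+s-t$ is bilinear and bounded by $2$, and
one original query evaluates it. Since $s\ge\phi(x)$ and $t\ge\psi(y)$, the
duality gap of $(x,y)$ is at most that of the lifted pair.

\subsection{Inexact answers}

The algorithm of Theorem~\ref{thm:game} needs only $O(\log(d/\eps))$ bits of
each answer. Let $Q$ be its total number of measurements, and suppose that
every payoff is reported with an adversarial error of at most $\eps/Q^2$. A
measurement in direction $u$ then has error at most $\norm{u}\eps/Q^2$. This is
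at most $1/Q\le1/r$ unless $\norm{u}>Q/\eps$. By Markov's inequality and a
union bound, such a direction occurs with probability at most $\eps$. The gap
never exceeds $2$, so the expected gap is at most $3\eps$.

\appendix

\section{Standard results}\label{app:standard}

The first fact is the $\ell$-position theorem of Lewis, Figiel and
Tomczak-Jaegermann~\cite{FT79}, combined with Pisier's bound on the
$K$-convexity constant; see~\cite[Chapters 2 and 3]{Pisier89}.

\begin{fact}\label{fact:position}
For every norm on $\R^n$ there is an invertible matrix $M$ such that
$\E\norm{M\gamma}\cdot\E\norm{M^{-\top}\gamma}_*\le Cn\log(2n)$.
\end{fact}

Scaling $M$ gives the normalization in~\eqref{eq:position}. The next two facts
are stated with the radius of $\sset$ bounded by $2W(\sset)$.

\begin{fact}[Gaussian maxima and concentration~\cite{LT91}]\label{fact:conc}
Let $\sset\subset\R^n$ be finite and nonempty. Then
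$W(\sset)\le\sqrt{2\log(2|\sset|)}\,\max_{x\in\sset}\norm{x}_2$. For $q\ge1$,
we have $\max_{x\in\sset}|\inner{\gamma}{x}|\le3qW(\sset)$ with probability at
least $1-e^{-q^2/2}$.
\end{fact}

\begin{fact}[Matrix deviation~\cite{LMPV17}]\label{fact:dev}
Let $\sset\subset\R^n$ be bounded, let $U\in\R^{r\times n}$ have independent
standard Gaussian entries, and let $q\ge1$. With probability at least
$1-2e^{-q^2}$,
\[
\sup_{x\in\sset}\big|\norm{Ux}_2-\sqrt r\,\norm{x}_2\big|\le Cq\,W(\sset).
\]
\end{fact}

\section{Proof of Lemma~\ref{lem:noise}}\label{app:noise}

For $\rho\in[-1,1]$ define
$P_\rho f(v)=\E f(\rho v+\sqrt{1-\rho^2}\,\gamma')$. Choose a measurable map
$\xi:\R^n\to\ball_*$ with
$\inner{\xi(v)}{P_sf(v)-P_0f(v)}=\norm{P_sf(v)-P_0f(v)}$, and set
\[
p(\rho)=\E\inner{\xi(\gamma)}{P_\rho f(\gamma)}.
\]
Then $|p|\le1$ on $[-1,1]$, and the quantity to be bounded is $p(s)-p(0)$. If
$s>1/4$, it is at most $2\le8Ls$. So assume that $s\le1/4$.

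Let $f_j$ and $\xi_j$ be the degree-$j$ components of $f$ and $\xi$ in the
Hermite expansion. Since $P_\rho f=\sum_j\rho^jf_j$, we have
$p(\rho)=\sum_ja_j\rho^j$ with $a_j=\E\inner{\xi_j(\gamma)}{f_j(\gamma)}$. By
John's theorem there is a Euclidean norm $|\cdot|$ with
$|x|\le\norm{x}\le\sqrt n\,|x|$. Its dual satisfies
$|g|_*\le\sqrt n\,\norm{g}_*$. Orthogonality of the Hermite components and the
Cauchy--Schwarz inequality give
\[
\sum_j|a_j|\le\big(\E|\xi(\gamma)|_*^2\big)^{1/2}
\big(\E|f(\gamma)|^2\big)^{1/2}\le\sqrt n .
\]
Let $\bar p(\rho)=\sum_{j\le L}a_j\rho^j$. For $|\rho|\le1/2$,
\[
|p(\rho)-\bar p(\rho)|\le\sqrt n\,2^{-L}|\rho|\le|\rho|/2,
\]
so $|\bar p|\le5/4$ on $[-1/2,1/2]$. Bernstein's inequality for polynomials of
degree $L$ on this interval gives
\[
|\bar p'(\rho)|\le\frac{5L/4}{\sqrt{1/4-\rho^2}}\le3L
\qquad\text{for }|\rho|\le1/4 .
\]
Therefore $p(s)-p(0)\le3Ls+s/2\le8Ls$. \qed

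\end{document}
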